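\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand\PP{\mathbb{P}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\FF{\mathbb{F}}
\newcommand\oo{\mathcal{O}}
\newcommand\F{\mathcal{F}}
\newcommand\G{\mathcal{G}}
\newcommand\Alt{\mathfrak{A}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{EPW sextics and the holonomy of Calabi--Yau hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Calabi--Yau hypersurface of dimension $n\geq 3$ with canonical singularities has restricted holonomy $SU(n)$, unless it is an EPW sextic. In particular, EPW sextics are the only hypersurfaces that are finite quotients of irreducible symplectic varieties of dimension at least four. We also find the sextics whose holonomy is smaller than $Sp(2)$. Exactly one of them is flat: the very special EPW sextic is the only analogue of the Kummer quartic in higher dimension.
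\end{abstract}

\maketitle

\section{Introduction}

A \emph{Calabi--Yau hypersurface} is, in this paper, a complex hypersurface $Y\subset\PP^{n+1}$ of degree $n+2$ with canonical singularities. Its smooth locus carries a Ricci-flat K\"ahler metric in the hyperplane class \cite{EGZ}. We call the restricted holonomy group of this metric the \emph{holonomy} of $Y$. For smooth $Y$ it is $SU(n)$. Singularities can make it drop, as the Kummer quartic shows.

A second source of special holonomy was found by Eisenbud, Popescu and Walter \cite{EPW}. A Lagrangian subspace $A\subset\bigwedge^3\C^6$ defines the locus
$$Y_A=\{[v]\in\PP^5:\ A\cap(v\wedge{\textstyle\bigwedge^2}\C^6)\neq 0\},$$
which is called an \emph{EPW sextic} if it is not all of $\PP^5$. O'Grady \cite{OG} proved that the general one is doubly covered by an irreducible holomorphic symplectic (IHS) fourfold, so its holonomy is $Sp(2)$.

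One would like to find other IHS varieties, smooth or singular, as covers of hypersurfaces. Our main result says that the search ends with the EPW sextics.

\begin{thm}\label{main}
Let $Y$ be a Calabi--Yau hypersurface of dimension $n\geq 3$. The holonomy of $Y$ is a proper subgroup of $SU(n)$ if and only if $n=4$ and $Y$ is an EPW sextic.
\end{thm}

\begin{cor}\label{corIHS}
Let $X$ be a projective IHS variety, possibly singular, of dimension at least four. If the quotient of $X$ by a finite group is isomorphic to a hypersurface in a projective space, then this hypersurface is an EPW sextic.
\end{cor}

Donten-Bury, van Geemen, G.~Kapustka, M.~Kapustka and Wi\'sniewski \cite{DGKKW} discovered an EPW sextic which is the quotient of an Abelian fourfold by a group of order $64$. This \emph{very special EPW sextic} is singular along $60$ planes. Twenty of them form a largest finite complete family of incident planes, and the uniqueness of that family was studied in \cite{KV}. We show that the sextic is unique among all flat hypersurfaces of dimension at least three.

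Let $\ell=(\ell_1,\dots,\ell_6)$ be linear forms on $\C^3$ whose squares are linearly independent. Let $M_1,\dots,M_6$ be the basis of symmetric $3\times3$ matrices dual to $\ell_1^2,\dots,\ell_6^2$, and put
$$Y_\ell=\{\det(z_1^2M_1+\dots+z_6^2M_6)=0\}\subset\PP^5.$$

\begin{thm}\label{flat}
Let $Y$ be a Calabi--Yau hypersurface of dimension $n\geq3$ whose holonomy is neither $SU(n)$ nor $Sp(2)$. Then $Y$ is projectively equivalent to some $Y_\ell$. If the holonomy is trivial, that is, if $Y$ is a quasi-\'etale quotient of an Abelian variety, then $Y$ is the very special EPW sextic.
\end{thm}

This gives an analogue of the characterization of Kummer quartics by their $16$ nodes.

\begin{cor}\label{cor60}
The two-dimensional part of the reduced singular locus of a sextic fourfold with canonical singularities has degree at most $60$. Equality holds only for the very special EPW sextic.
\end{cor}

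The closest earlier work concerns smooth IHS fourfolds with $b_2=23$. Their relation with EPW sextics is studied in \cite{OG,Ka}, and they were recently shown to be of $K3^{[2]}$-type \cite{FWZ}. The recognition of an EPW sextic from a resolution by $\Omega^3_{\PP^5}(3)$ comes from \cite{EPW,OG}. Here we assume nothing about the dimension, the degree, the Betti numbers or the smoothness of the cover. Finite linear groups with hypersurface invariants were studied by Nakajima \cite{Na}; we need only a few elementary facts about them, which we prove. In dimension at least five we use results on finite linear groups \cite{GT,HM} that depend on the classification of finite simple groups.

In Section \ref{secCover} we reduce the problem to quotients of IHS fourfolds, of products of two $K3$ surfaces, and of Abelian varieties. The first two cases are treated in Section \ref{secSextic}. In Section \ref{secFixed} we derive two relations between the fixed loci on an Abelian variety. They are applied to fourfolds in Section \ref{secFour} and to the other dimensions in Section \ref{secOther}. The results above are proved in Section \ref{secProof}.

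\medskip
\noindent{\bf Notation.}\par
\begin{tabular}{ll}
$\Sigma_n,\ \Alt_n$ & symmetric and alternating groups\\
$\Z_m,\ \omega$ & cyclic group of order $m$, primitive cube root of unity\\
$W^+$ & elements of determinant one in a linear group $W$\\
$v_p$ & $p$-adic valuation\\
$H$ & hyperplane class of $Y$\\
$X\to Y=X/G$ & Galois cover which is quasi-\'etale, i.e.\ \'etale in codimension one\\
$\varphi,\ L$ & the map $X\to\PP^{n+1}$ and the line bundle $\varphi^*\oo(1)$
\end{tabular}

\noindent Our $K3$ surfaces may have Du Val singularities. A \emph{reflection} is a linear map of finite order whose fixed space, its \emph{mirror}, is a hyperplane. A \emph{bireflection} has a fixed space of codimension two.

\section{The covers of a Calabi--Yau hypersurface}\label{secCover}

From now on $Y$ is a Calabi--Yau hypersurface of dimension $n\geq3$. Its complement in $\PP^{n+1}$ is smooth and affine, so the Lefschetz theorem applies: $Y$ is simply connected, and for a Galois cover $X\to Y$ we have
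\begin{equation}\label{lef}
H^k(X,\Q)^G=H^k(Y,\Q)=H^k(\PP^{n+1},\Q)\qquad(k<n).
\end{equation}

\subsection{The decomposition}
We use the singular Beauville--Bogomolov theorem \cite{Dr,GGK,HP}. It provides a finite quasi-\'etale cover $X_0\times X_1\times\dots\times X_r\to Y$, where $X_0$ is Abelian and every other factor is irreducible Calabi--Yau or IHS. The last two conditions mean that, on every quasi-\'etale cover, the algebra of reflexive forms is generated by a volume form or by a symplectic form respectively. The holonomy of $Y$ is the product of the corresponding groups $SU$ and $Sp$, one for each $i\geq1$.

\begin{prop}\label{reduce}
If the holonomy of $Y$ is not $SU(n)$, then $Y$ has a quasi-\'etale Galois cover $X$ which is an IHS fourfold, a product of two $K3$ surfaces, or an Abelian variety. In the second case $G$ permutes the factors.
\end{prop}

\begin{proof}
Let $X\to Y$ be the Galois closure of the product above. If $r=0$, then $X$ is Abelian by purity of the branch locus. Assume that $r\geq1$, and let $h$ be the pull-back to $X$ of an ample class on $X_1$. The group $G$ acts by isometries, so it permutes the foliations defined by $X_1,\dots,X_r$ and preserves the one defined by $X_0$.

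The class $\sum_g g^*h$ is nef, non-zero and invariant, so it is a positive multiple of $L$ by \eqref{lef}. It vanishes on curves in the direction of $X_0$. Hence $X_0$ is a point.

Suppose that $r\geq2$. If $n\geq5$, then $\sum_g g^*h^2$ is a positive multiple of $L^2$. But it vanishes on a surface lying over a product of general curves in $X_1$ and $X_2$. So $n=4$ and there are two $K3$ factors. Their quasi-\'etale Galois covers are $K3$ surfaces and have bounded degree \cite{Mu}. We can thus assume that $X_1$ and $X_2$ have no such covers, and then $X=X_1\times X_2$.

Finally let $r=1$, so that $X$ is IHS, with form $\sigma$. The Fujiki relation says that $\alpha^n$ is a non-zero multiple of $q(\alpha)^{n/2}$, for a non-degenerate quadratic form $q$ on $H^2(X)$ \cite{Sch}. Differentiating it twice shows that $\Sym^2H^2(X)\to H^4(X)$ is injective. Thus $\sigma\bar\sigma$ and $L^2$ are independent invariant classes, and \eqref{lef} gives $n=4$.
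\end{proof}

\subsection{The differential of $\varphi$}\label{porteous}
Let $\Gamma\subset SL_2(\C)$ be finite and non-trivial, with basic invariants of degrees $e_1,e_2,e_3$. The maximal minors of their Jacobian matrix generate an ideal of colength
\begin{equation}\label{mGamma}
m(\Gamma)=\sum_{i<j}(e_i-1)(e_j-1)=|\Gamma|(\mu+1)-1,
\end{equation}
where $\mu$ is the Milnor number of $\C^2/\Gamma$. The first expression comes from the Hilbert--Burch resolution, and the second is checked on the ADE list. In particular $m(\Z_k)=k^2-1$.

Where $X$ is an orbifold, $d\varphi\colon T_X\to\varphi^*T_{\PP^{n+1}}$ is a map of orbibundles of ranks $n$ and $n+1$. It degenerates exactly over the singular locus of $Y$. Over a transversal singularity $\C^2/\Gamma$ it does so with multiplicity $m(\Gamma)$, computed in a smooth chart. By the Porteous formula, the degeneracy cycle has class
\begin{equation}\label{port}
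\binom{n+2}{2}L^2-c_2^{\rm orb}(X).
\end{equation}

\section{The double covers of a sextic fourfold}\label{secSextic}

In this section $n=4$.

\subsection{The sheaf $\eta$}
A character of $G$ of order two defines a double cover of $Y$ and a direct summand $\eta$ of the direct image of $\oo_X$. The sheaf $\eta$ is Cohen--Macaulay of rank one. It is non-trivial and its reflexive square is $\oo_Y$. The Kawamata--Viehweg theorem on $X$ gives $H^i(\eta(k))=0$ for $i,k>0$. By Serre duality $\chi(\eta(k))$ is an even polynomial in $k$.

\begin{lemm}\label{eta}
We have $h^0(\eta(1))\leq1$. Suppose that, in codimension two, the double cover is branched only along surfaces of transversal type $A_1$, of total degree $t$. Then
$$h^0(\eta(1))=4-t/8+\chi(\eta).$$
\end{lemm}

\begin{proof}
Let $s_1,s_2$ be independent sections of $\eta(1)$. The products $s_is_j$ are quadrics $Q_{ij}$, and $Q_{11}Q_{22}=Q_{12}^2$ on $Y$. Since $Y$ has degree six, this holds on $\PP^5$. As $Q_{12}/Q_{11}$ is not constant, unique factorization gives $Q_{11}=l^2$ with $l$ linear. Then $s_1/l$ trivializes $\eta$, a contradiction.

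On a general surface section the cover is branched at $t$ nodes, so there $\chi(\eta)=\chi(\oo)-t/4$. Since $\chi(\oo_Y(k))=k^4/4+15k^2/4+2$, we obtain
$$\chi(\eta(k))=k^4/4+(15/4-t/8)k^2+\chi(\eta).\qedhere$$
\end{proof}

\subsection{The Lagrangian subspace}
Let $\F\subset\bigwedge^3\C^6\otimes\oo_{\PP^5}$ be the Lagrangian subbundle with fibers $v\wedge\bigwedge^2\C^6$. It is isomorphic to $\Omega^3_{\PP^5}(3)$. So it is simple, $H^0(\F)=H^1(\F)=0$, and $H^0(\F^*)=\bigwedge^3\C^6$.

\begin{prop}\label{epw}
If $h^1(\eta)=0$ and $h^2(\eta)=1$, then $Y$ is an EPW sextic. Conversely, the holonomy of an EPW sextic with canonical singularities is not $SU(4)$.
\end{prop}

\begin{proof}
We have $\chi(\eta(k))=k^4/4+\beta k^2+1$ for some $\beta$, so $h^0(\eta(2))=4h^0(\eta(1))\leq4$. A non-zero section of $\eta(1)$ would give six independent sections of $\eta(2)$. Hence both spaces vanish, $\beta=-5/4$ and $h^0(\eta(3))=10$. The Beilinson spectral sequence of $\G=\eta(3)$ now has only two terms, and it gives a resolution of $\G$ by $\F$ and $\oo^{10}$.

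The map $\F\to\oo^{10}$ is defined by ten independent sections of $\F^*$. They span a subspace $A\subset\bigwedge^3\C^6$, and the resolution becomes
\begin{equation}\label{res}
0\to\F\to A^*\otimes\oo_{\PP^5}\to\G\to0,
\end{equation}
where the first map is the wedge pairing. By duality $\mathcal{E}xt^1(\G,\oo_{\PP^5})\cong\G$. As $\F^*=(\bigwedge^3\C^6\otimes\oo)/\F$, the dual of \eqref{res} can be rewritten as
$$0\to\F\to({\textstyle\bigwedge^3}\C^6/A)\otimes\oo_{\PP^5}\to\G\to0.$$
Both sequences are the evaluation sequence of $\G$. So they are isomorphic, by an isomorphism which is a scalar on $\F$. The fibers of $\F$ span $\bigwedge^3\C^6$, hence the pairing map $\bigwedge^3\C^6\to A^*$ factors through $\bigwedge^3\C^6/A$. Thus $A$ is Lagrangian, and the support of $\G$ is $Y=Y_A$.

Conversely, let $Y=Y_A$ and define $\G$ by \eqref{res}. It is Cohen--Macaulay of rank one on $Y$, and it is self-dual as above. So $\G(-3)$ has trivial reflexive square, and $H^2(\G(-3))=H^3(\Omega^3_{\PP^5})\neq0$. The associated quasi-\'etale double cover has $H^2(\oo)\neq0$. By Hodge symmetry \cite{GKP} it has a non-zero reflexive $2$-form.
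\end{proof}

\subsection{The products of two $K3$ surfaces}

\begin{prop}\label{k3}
Let $X=S_1\times S_2$ be a product of $K3$ surfaces, and suppose that $G$ permutes the factors. Then $Y\cong Y_\ell$ for some $\ell$, and $Y$ is an EPW sextic. If $Y$ has trivial holonomy, then the lines $\ell_i=0$ are the six lines joining four general points of $\PP^2$.
\end{prop}

\begin{proof}
As $b_2(Y)=1$, the subgroup $G_0$ preserving both factors has index two. An element acting trivially on one factor is symplectic on the other. After dividing by all such elements, we may assume that $G_0$ acts faithfully on each factor. Write $L=h_1\boxtimes h_2$ and $u=h_1^2=h_2^2$. From $L^4=6|G|$ we get $|G|=u^2$.

We first determine $G$. Let $p\in S_2$ be general. If $g\neq1$ fixes a point of $S_1\times\{p\}$, then $g\notin G_0$ and $g^2=1$, so $g$ fixes the graph of an isomorphism $S_2\to S_1$. Let $\nu$ be the number of these involutions. We restrict \eqref{port} to $S_1\times\{p\}$. Each graph contributes $3$ to the degeneracy cycle. A singular point of $S_1$ contributes $\mu+1-1/|\Gamma|$, and these last numbers add up to $24-c_2^{\rm orb}(S_1)$. Therefore
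$$3\nu+24=15u.$$
The double cover $X/G_0\to Y$ is branched along the images of the graphs, which have total degree
$$t=\frac{2\cdot4u\,\nu}{|G|}=40-\frac{64}{u}.$$
For this cover $\chi(\eta)\in\{0,1\}$, so Lemma \ref{eta} leaves $u=4$ or $u=8$. The first value would give $\nu=12>|G_0|=8$. Hence $u=8$ and $\nu=32=|G_0|$.

So every element outside $G_0$ is an involution. We use one of them to identify $(S_1,h_1)$ and $(S_2,h_2)$ with a single pair $(S,h)$. Then $G_0=\{(a,a^{-1}):a\in\Gamma\}$ for an abelian group $\Gamma\subset{\rm Aut}(S)$ of order $32$.

Next we describe $\varphi$. Put $U_k=H^0(S,kh)$, so that $\dim U_1=6$ and $\dim U_2=18$. Each involution acts trivially on $L$ along its graph. Hence $H^0(\oo_Y(1))$ consists of the symmetric tensors $T\in U_1\otimes U_1$ such that $(a\otimes1)T=(1\otimes a)T$, for all lifts $a$ to $h$ of elements of $\Gamma$. Such a tensor satisfies
$$(ab\otimes1)T=(1\otimes ba)T=(ba\otimes1)T.$$
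The commutator of two lifts is a scalar, so the lifts commute. Decomposing $U_k$ into eigenspaces, we find
\begin{equation}\label{sym}
H^0(\oo_Y(k))=\bigoplus_\psi\Sym^2U_{k,\psi}.
\end{equation}
For $k=1$ this shows that $U_1$ has a basis $x_1,\dots,x_6$ with distinct characters, and that $\varphi$ is given by $z_i=x_i(p)x_i(p')$. Since $(a,1)\notin G$ for $a\neq1$, the group $\Gamma$ acts faithfully on $\PP(U_1)$.

Now take $k=2$ and put $b_\psi=\dim U_{2,\psi}$. The $21$ monomials $z_iz_j$ form a basis of \eqref{sym}. So $\sum\binom{b_\psi}{2}=3$, and exactly $\binom{b_\psi+1}{2}$ monomials $x_ix_j$ have character $\psi$. These monomials span $U_{2,\psi}$, no two are proportional on $S$, and no two share a variable.

Suppose that $b_\psi=2$ for three characters. Then the quadrics containing the image of $S$ in $\PP^5$ are spanned by three trinomials $Q_1,Q_2,Q_3$. The map $\Sym^2U_1\to U_2$ is onto, so $h$ is not hyperelliptic. By \cite{SD}, either the $Q_i$ cut out the image of $S$, or they are the minors of a $2\times3$ matrix of linear syzygies. We could choose such a matrix with eigenvectors as entries, and its minors would have at most two terms. So the $Q_i$ cut out the image.

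For all $i,j$ there is a point of $S$ with $x_i=x_j=0$. As $\varphi$ has no base points, the image of $S$ therefore misses the coordinate lines. Thus every $x_i^2$ occurs in some $Q_k$, and if $x_i^2$ and $x_j^2$ occur in the same quadric, then $x_ix_j$ occurs in another one. There is room for only three mixed monomials. So, after renumbering, the monomials of the three quadrics are
$$\{x_1^2,x_2^2,x_3x_4\},\qquad\{x_3^2,x_4^2,x_5x_6\},\qquad\{x_5^2,x_6^2,x_1x_2\}.$$
Only $16$ diagonal projective transformations preserve each of these quadrics. This contradicts $|\Gamma|=32$.

Hence $b_\psi=3$ for one character, and its six monomials are the $x_i^2$. It follows that $\Gamma=\Z_2^5$ and that $x_i^2=\ell_i$ for linear forms $\ell_i$ on $\PP^2=S/\Gamma$, whose squares are independent. The matrix $\sum z_i^2M_i$ is the symmetric product of the images of $p$ and $p'$ in $\C^3$. It has rank at most two, so $Y=Y_\ell$. The group $G$ has exponent two, and it acts on $H^2(\oo_X)=\C^2$ by two distinct characters. They are non-trivial because $H^2(\oo_Y)=0$. By Proposition \ref{epw}, $Y$ is an EPW sextic.

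Finally, $S$ is the $\Z_2^5$-cover of $\PP^2$ branched along six distinct lines. No four of them are concurrent, and $S$ has four nodes over each triple point. If the holonomy is trivial, then $c_2^{\rm orb}(S)=0$, so there are $16$ nodes and four triple points. This gives the last assertion.
\end{proof}

\section{The fixed points of $G$ on an Abelian variety}\label{secFixed}

In Sections \ref{secFixed}--\ref{secOther} the cover $X=V/\Lambda$ is an Abelian variety. After dividing by the translations in $G$, we identify $G$ with a subgroup of $SL(V)$. We do not assume that $G$ fixes a point of $X$. The group has the following properties.
\begin{enumerate}
\item[(G1)] $V$ is irreducible, and $\bigwedge^2V$ is irreducible if $n\geq5$. This follows from \eqref{lef}, because $H^{p,p}(X)^G=\End_G\bigwedge^pV$.
\item[(G2)] $V\oplus\overline V$ is defined over $\Q$. So the character field of $V$ is $\Q$ or imaginary quadratic, and real traces are integers.
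\item[(G3)] $G$ is generated by bireflections which have fixed points on $X$. Indeed, $G$ is generated by stabilizers because $Y$ is simply connected. A finite linear group whose invariants form a complete intersection is generated by elements with fixed space of codimension at most two \cite{KW}.
\end{enumerate}

\subsection{The polarization}
Put $\kappa=h^0(X,L)$. Computing $L^n$ in two ways gives
\begin{equation}\label{degree}
n!\,\kappa=(n+2)\,|G|.
\end{equation}
For a prime $p$, let $V_p$ be a reduction of $V$ to $\overline\FF_p$.

\begin{lemm}\label{val}
The number $2v_p(\kappa)$ is a sum of dimensions of composition factors of $V_p$, with repetitions allowed. In particular, if $V_p$ is irreducible, then $n$ divides $2v_p(\kappa)$. If moreover $n=2v_p(\kappa)$, then $V_p$ has an invariant symplectic form.
\end{lemm}

\begin{proof}
The kernel of the polarization $L$ is a $G$-module of order $\kappa^2$ with an invariant symplectic pairing. Over $\overline\FF_p$, the composition factors of its $p$-part occur in $\Lambda\otimes\overline\FF_p$, hence in $V_p\oplus V_p^*$.
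\end{proof}

\subsection{The strata}
A \emph{stratum} is a connected component $T$ of the fixed locus of a non-trivial subgroup of $G$. Its pointwise stabilizer $G_T$ acts on the normal space $N_T$ without fixed vectors. As $Y$ is a hypersurface, $\C[N_T]^{G_T}$ has $\dim N_T+1$ minimal generators and one relation. We write $e_T$ for the degree of the relation. The letters $B$ and $D$ denote strata of codimension two and three respectively, and $m_B=m(G_B)$.

\begin{prop}\label{rel}
In the cohomology of $X$ we have
\begin{equation}\label{relA}
\sum_Bm_B[B]=\binom{n+2}{2}L^2,
\end{equation}
and in the cohomology of each $B$ we have
\begin{equation}\label{relB}
\sum_{D\subset B}(e_D-e_B)[D]=(n+2)L|_B.
\end{equation}
\end{prop}

\begin{proof}
The first relation is \eqref{port}. For the second, consider $\mathcal T=\mathcal{E}xt^1(\Omega_Y,\oo_Y)$. It is the restriction of $\oo(n+2)$ to the singular scheme of $Y$, so its pull-back to $B$ is $L^{n+2}|_B$.

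At a general point of a stratum $T$, flat coordinates identify $Y$ with $T\times N_T/G_T$. There $\mathcal T$ has a generator, dual to the relation, of degree $-e_T$ for the scaling of $N_T$. For $T=B$ this generator is invariant under translations. It thus defines a section $s$ of $L^{n+2}|_B$ without zeros on the complement of the smaller strata. At a general point of $D$, let $x$ be a linear coordinate on $B$ which vanishes on $D$. Comparing degrees for the scaling of $N_D$, we see that $s$ is $x^{e_D-e_B}$ times a local generator.
\end{proof}

\begin{lemm}\label{inv}
\begin{enumerate}
\item Suppose that $G_T=W^+$, where $W$ is generated by reflections of order two and has $k$ mirrors. Then $e_T=2k$. If $T$ has codimension two, then $m_T\leq\frac32k(k-1)$.
\item Suppose that $G_T$ preserves a decomposition $N_T=\C\oplus U$ and acts on $\C$ by a character of order $r$. Then its image $R$ in $GL(U)$ is generated by reflections, and the pointwise stabilizer of each mirror has order $r$. If $r=2$, then $G_T=(\{\pm1\}\times R)^+$.
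\end{enumerate}
\end{lemm}

\begin{proof}
(1) The invariants of $W^+$ are generated by those of $W$ and the Jacobian $J$, which has degree $k$. The relation expresses $J^2$. In rank two the degrees of $W$ satisfy $d_1+d_2=k+2$. So \eqref{mGamma} gives
$$m_T=(d_1-1)(d_2-1)+k(k-1)\leq k^2/4+k(k-1),$$
and $k\geq2$.

(2) Let $y$ be the coordinate on $\C$, and note that $r\geq2$. The minimal generators include $y^r$ and an element $yf$ with $f\in\C[U]$. This leaves at most $\dim U$ generators for $\C[U]^R$. So $R$ is a reflection group, and there are no further generators. For $j<r$, the invariants of degree $j$ in $y$ are therefore generated by $y^jf^j$ over $\C[U]^R$. Now $f$ vanishes on every mirror. On the other hand, the generator of a module of semi-invariants vanishes on a mirror to an order smaller than the order of its stabilizer \cite{St}. Taking $j=r-1$, we see that this stabilizer has order at least $r$. Its order divides $r$, because $G_T\subset SL(N_T)$.
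\end{proof}

\section{The quotients of Abelian fourfolds}\label{secFour}

In this section $n=4$, so $\kappa=|G|/4$. A \emph{splitting} is a decomposition $V=V_1\oplus V_2$ into two planes which are permuted by $G$. It is \emph{good} if some $g\neq1$ with a fixed point on $X$ acts trivially on $V_2$.

\begin{prop}\label{four}
There exists a good splitting. Consequently $Y$ is a quotient of a product of $K3$ surfaces as in Proposition \ref{k3}.
\end{prop}

Let us explain the consequence. The planes of a good splitting are the image and the kernel of $g-1$, so they are tangent to Abelian surfaces $X_1,X_2\subset X$. The lattice of $X_1\times X_2$ is $G$-stable, hence $X_1\times X_2\to Y$ is Galois. The deck transformations which act trivially on one factor are symplectic on the other, and they are not all translations. Dividing by them gives the product of $K3$ surfaces.

The existence of a good splitting follows from the next four lemmas.

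\subsection{The groups with a splitting}

\begin{lemm}\label{nodal}
If $G_B=\Z_2$ for all $B$, then there is a good splitting.
\end{lemm}

\begin{proof}
By \eqref{relA} we have $\sum_BL^2\cdot B=30|G|$. An involutive bireflection has trace $-2$ on $\bigwedge^2V$. The holomorphic Lefschetz formula then gives, for $k>0$,
$$\dim H^0(X,\Omega^2_X\otimes L^k)^G=\tfrac32k^4-\tfrac{15}2k^2+\dim\End_G{\textstyle\bigwedge^2}V.$$
Here the polynomial is even by Serre duality, and its constant term is given by \eqref{lef}. Taking $k=1$, we find $\dim\End_G\bigwedge^2V\geq6$.

The skew endomorphisms of the quadratic space $\bigwedge^2V$ form the representation $\mathfrak{sl}(V)$, which has no invariants. So $\End_G\bigwedge^2V$ consists of symmetric maps, and it is commutative. Hence $\bigwedge^2V$ is a sum of six characters, and $G$ is abelian modulo $\pm1$. The eigenspaces of the generator of any $G_B$ now form a good splitting.
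\end{proof}

\begin{lemm}
If there is a splitting, then there is a good one.
\end{lemm}

\begin{proof}
Let $G_0$ be the stabilizer of $V_1$, and suppose that the splitting is not good. Then each group $G_T\cap G_0$ acts faithfully on $V_1$ and on $V_2$. So a surface $B$ is of one of two kinds. Either its tangent space is a graph and $G_B=\Z_2$, or its tangent space is the sum of a line in $V_1$ and a line in $V_2$, and $G_B=\Z_k\subset G_0$.

A group $G_D$ cannot lie in $G_0$. Otherwise $D$ would be tangent to $V_1$, say, and $G_D$ would act faithfully on the line $V_1\cap N_D$. By Lemma \ref{inv}(2) it would then fix a line in $V_2$ as well. It follows that $G_D$ is dihedral of order $2k$ for some $k\geq2$. Thus $e_D=2k+2$, and $D$ lies on $k$ surfaces of the first kind and on one of the second kind.

Let $\delta$ be the total $L$-degree of the surfaces of the first kind. Let $\delta_k$ and $\lambda_k$ be the total degrees of the surfaces of the second kind and of the curves $D$ with a given $k$. Summing \eqref{relB} gives $6\delta_k=2\lambda_k$ and $6\delta=\sum2k(k-1)\lambda_k$. Hence
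$$\delta=\sum k(k-1)\delta_k.$$
The $G_0$-modules $V_1$ and $V_2$ are irreducible and not isomorphic. So $L=\theta_1+\theta_2$, with $\theta_i$ a constant form on $V_i$. Multiplying \eqref{relA} by $\theta_1^2$ gives $\frac34\delta=\frac{15}6L^4$. Multiplying it by $L^2$ gives $3\delta+\sum(k^2-1)\delta_k=15L^4$. Therefore
$$\sum(k^2-1)\delta_k=\tfrac32\sum k(k-1)\delta_k.$$
This forces $\delta_k=0$ for $k\geq3$, and Lemma \ref{nodal} applies.
\end{proof}

\subsection{The other groups}

\begin{lemm}
The linear group $G$ is not primitive.
\end{lemm}

\begin{proof}
Suppose that it is. By (G2), no subgroup $SL_2(5)$ acts by copies of a two-dimensional representation. So $G$ has an irreducible normal subgroup which is quasi-simple or a $2$-group of symplectic type.

In the first case this subgroup is $\Alt_5$, $SL_2(7)$, or one of $SL_2(5)$, $SL_2(9)$, $2.\Alt_7$, $Sp_4(3)$ \cite{HM}. Take $p=3$, $7$ or $5$ respectively. Then $V_p$ is irreducible and $v_p(\kappa)=1$, contrary to Lemma \ref{val}.

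In the second case $G$ is an extension of a subgroup of $\Sigma_6$ by a $2$-group, and $V_p$ is irreducible for odd $p$. A primitive group is not a $2$-group. So Lemma \ref{val} shows that $v_5(\kappa)=0$, that $v_3(\kappa)=2$, and that $V_3$ is symplectic. But then $G$ contains the central product of two copies of $SL_2(3)$, acting on $\C^2\otimes\C^2$. Modulo $3$ this representation is irreducible and orthogonal, a contradiction.
\end{proof}

\begin{lemm}
If $G$ is monomial, then there is a splitting.
\end{lemm}

\begin{proof}
Suppose that there is none. Then $G$ permutes the coordinates through $\Alt_4$ or $\Sigma_4$. Let $\Delta$ be the diagonal subgroup. It is not scalar: otherwise the preimage of $\Alt_4$ would be reducible, hence of index two, and it would give a splitting.

If an odd prime $p$ divides $|\Delta|$, then $\Delta$ contains all diagonal matrices of order $p$ and determinant one, because these form a simple $\Alt_4$-module. By (G2) this requires $p=3$. If $\Delta$ were a $2$-group, then $V_3$ would be irreducible with $v_3(\kappa)=1$. So $\Z_3^3\subset\Delta$, the character field is $\Q(\omega)$, and the entries of $\Delta$ are sixth roots of unity. The coordinate axes are tangent to elliptic curves $E_1,\dots,E_4\subset X$.

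Assume first that the $2$-part of $\Delta$ is not scalar, so that $\Delta=\Z_6^3$. For a primitive sixth root $\zeta$ the number $1-\zeta$ is a unit. It follows that $X=E_1\times\dots\times E_4$, and that $\diag(\zeta,\bar\zeta,\zeta,\bar\zeta)$ has a unique fixed point. We take this point as the origin; it is fixed by $\Delta$. Let $q_2\in E_2$ have order two and let $q_3\in E_3\setminus\{0\}$ be fixed by $\omega$. The curve $\{(0,q_2,q_3)\}\times E_4$ is a stratum with group $\Z_6$, which acts by characters of orders $6$, $2$ and $3$. This contradicts Lemma \ref{inv}(2).

So the $2$-part of $\Delta$ is scalar, and $v_2(\kappa)\leq2$. The module $V_2$ is irreducible and not self-dual, hence $v_2(\kappa)=0$ by Lemma \ref{val}. Thus $|G|=324$ and $G=\Z_3^3\rtimes\Alt_4$, with $\Alt_4$ acting by permutation matrices.

We claim that $G$ fixes a point. By (G3), after rescaling the coordinates there is a surface $B$ with tangent space $\{(a,a,a,b)\}$. The Hermitian form of $L|_B$ is proportional to $3|a|^2+|b|^2$. That of a curve $D\subset B$ is proportional to $|a|^2$ or to some $|b-\omega^ja|^2$. By \eqref{relB} both kinds occur. The stabilizer of a point where they meet maps onto $\Alt_4$ and contains a non-trivial diagonal element, so it is $G$. We take this point as the origin.

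Let $q\in E_4\setminus\{0\}$ be fixed by $\omega$. If the $E_i$ meet only at $0$, then the stabilizer of $q$ is $\Z_3^3\rtimes\Z_3$, which again contradicts Lemma \ref{inv}(2). So $E_i\cap E_j=\{0,\pm q\}$ for $i\neq j$. These three points are fixed by $G$, which has no subgroup of index two.

Consider the stratum $B_0=E_3+E_4$, with group $\Z_3$ and $e_{B_0}=6$. The curves $D\subset B_0$ are $E_3$ and $E_4$, with $e_D=18$, and the fixed curves of the three reflections of $B_0$ which exchange them, with $e_D=8$. Those other than $E_3$ meet $E_3$ in $\{0,\pm q\}$. So \eqref{relB} gives
$$6L\cdot E_3=3\,(12+3\cdot2),\qquad L\cdot E_3=9,\qquad L^2\cdot B_0=2\cdot9^2/3=54.$$
By \eqref{relA} we must have $\sum m_B\,B\cdot B_0=810$.

Only the surfaces transversal to $B_0$ contribute to this sum. They are fixed by $g_0=\diag(1,1,\omega,\bar\omega)$, by an involution over $(13)(24)$ or $(14)(23)$, or by an element over a $3$-cycle which moves both $3$ and $4$. By conjugating $G_{B_0}$ we see that each intersection point is fixed by $g_0$, and in the last case by all of $\Delta$. Now $g_0$ has nine fixed points on $B_0$. Each of $0,\pm q$ contributes $8+18\cdot3+18\cdot8=206$. The other six have diagonal stabilizer $\Z_3^2$, so each of them contributes at most $8+6\cdot3=26$. The sum is at most $774$, a contradiction.
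\end{proof}

\section{The quotients of Abelian varieties of other dimensions}\label{secOther}

\begin{prop}\label{other}
If $X$ is an Abelian variety, then $n=4$.
\end{prop}

We begin with a consequence of \eqref{degree} and Lemma \ref{val}:
\begin{equation}\label{prime}
\text{if $p=n+2$ is prime, then $p$ divides $|G|$.}
\end{equation}
Indeed, otherwise $V_p$ is irreducible and $v_p(\kappa)=1$. For $n=3$, an element of order five would have eigenvalues $\zeta,\zeta^{\pm2},1$ by (G2), so its determinant would not be one. Hence $n\neq3$.

Let $n\geq5$. As $\bigwedge^2V$ is irreducible, $G$ is either monomial or primitive, and in the first case it permutes the coordinates primitively. We exclude the two cases in turn.

\subsection{The monomial groups}
If $n=5$, the Sylow $7$-subgroup of $G$ is diagonal and normal. It is non-trivial by \eqref{prime}, so it has no fixed vector. Then $6$ divides the rank of $\Lambda$, which is ten. So we may assume that $n\geq6$.

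Let $T$ be a stratum. The group $G_T$ fixes a general tangent vector of $T$. After rescaling the coordinates it therefore lies in a group $\Sigma_{a_1}\times\dots\times\Sigma_{a_s}\times M_c$, which we call the \emph{type} of $T$. Here the $a_i\geq2$ are the lengths of its non-trivial orbits on the non-zero coordinates of that vector, and $M_c$ is the monomial group on the $c$ zero coordinates. The codimension of $T$ is $c+\sum(a_i-1)$.

\begin{lemm}
There is a stratum $B$ of type $\Sigma_2\times\Sigma_2$.
\end{lemm}

\begin{proof}
By (G3) some $G_B$ is not diagonal. Its type is $\Sigma_2\times\Sigma_2$, $\Sigma_3$, $\Sigma_2\times M_1$ or $M_2$.

In the last case take $D\subset B$, which exists by \eqref{relB}. If $G_D$ permutes three coordinates transitively, it contains a bireflection of type $\Sigma_3$. If not, Lemma \ref{inv}(2) applies with $U=N_B$. The group $R$ then contains a non-diagonal reflection, which gives a bireflection of type $\Sigma_2\times\Sigma_2$ or $\Sigma_2\times M_1$.

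Suppose now that the type of $B$ is $\Sigma_3$ or $\Sigma_2\times M_1$. A primitive permutation group with a $3$-cycle or a transposition contains $\Alt_n$. So some conjugate $B'$ of $B$ involves three other coordinates. The tangent spaces of $B$ and $B'$ span $V$, hence $B\cap B'$ contains a stratum $T$. If its type is $\Sigma_3\times\Sigma_3$, then $G_T$ is larger than $\Z_3\times\Z_3$, whose invariants need six generators. If its type is $\Sigma_2\times\Sigma_2\times M_2$, then Lemma \ref{inv}(2) gives $G_T=W^+$ for a reflection group $W$ containing both transpositions. In both cases $G_T$ contains a double transposition.
\end{proof}

Fix such a stratum $B$, with $G_B$ generated by $(12)(34)$. Let $\Pi$ be the plane spanned by the fifth and sixth coordinate axes; it is tangent to $B$. We restrict \eqref{relA} to $B$ and compare it with the square of \eqref{relB}. Translates of Abelian subvarieties which are not transversal have zero product, so we obtain
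\begin{equation}\label{ratio}
\sum_Tz_T[T]=\frac{n+1}{2(n+2)}\sum_Ty_T[T]\qquad\text{in }H^4(B).
\end{equation}
Here $T$ runs over the strata in $B$ of codimension four in $X$, and
$$z_T=\sum_{B'}m_{B'},\qquad y_T=\sum_{D\neq D'}(e_D-e_B)(e_{D'}-e_B).$$
The first sum is over the $B'\supset T$ transversal to $B$. The second is over the ordered pairs with $T\subset D,D'\subset B$.

We evaluate \eqref{ratio}, as an identity of constant forms, on $\Pi$. Both sides are then positive. The value of $[T]$ is positive if $T$ is transversal to $\Pi$ in $B$, and it is zero otherwise. Since $\frac{n+1}{2(n+2)}>\frac38$, the next lemma gives a contradiction.

\begin{lemm}
If $T$ is transversal to $\Pi$ in $B$, then $z_T\leq\frac38y_T$.
\end{lemm}

\begin{proof}
The coordinates $x_1,x_3,x_7,\dots,x_n$ are independent on $T$. So either one of $\{1,2\}$ and $\{3,4\}$ is an orbit of $G_T$, or $T$ has type $\Sigma_3\times\Sigma_3$. In the first case Lemma \ref{inv}(2) applies with $r=2$. In the second, $G_T$ is $(\Sigma_3\times\Sigma_3)^+$ or a diagonal $\Sigma_3$, and the latter is excluded because its invariants need seven generators. Thus $G_T=W^+$, where $W$ is generated by reflections of order two.

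By Lemma \ref{inv}(1), $e_D-e_B$ is twice the number of mirrors which contain $D$ but not $B$. So $y_T$ is four times the number of ordered pairs of distinct mirrors whose intersection is transversal to $B$. If $k_{B'}$ mirrors contain $B'$, then
$$y_T=4\sum_{B'}k_{B'}(k_{B'}-1)\geq\tfrac83\sum_{B'}m_{B'}=\tfrac83z_T.\qedhere$$
\end{proof}

\subsection{The primitive groups}

\begin{lemm}\label{alt}
For $n\geq6$, the group $G$ has no normal subgroup $\Alt_{n+1}$ acting by the standard representation.
\end{lemm}

\begin{proof}
Otherwise $G\subset\C^*\cdot\Sigma_{n+1}$. The bireflections of determinant one in this group are even permutations, so $G=\Alt_{n+1}$ and $\kappa=(n+1)(n+2)/2$. Let $p$ be a prime factor of $(n+2)/\gcd(n,2)$. It does not divide $n+1$, so $V_p$ is irreducible. Lemma \ref{val} gives $p^{n/2}\leq(n+2)/\gcd(n,2)$, which is false.
\end{proof}

By \cite[Thm.~1.4]{GT}, a primitive subgroup of $SL_n(\C)$ with $n\geq11$ which is generated by bireflections has such a normal subgroup. It remains to consider $5\leq n\leq10$.

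By (G1), $V$ is not a tensor product, so every non-central normal subgroup of $G$ is irreducible. By (G2) the order of the center divides $4$ or $6$. Hence $G$ has an irreducible normal subgroup $S$ of one of three kinds: a quasi-simple group, a central product of several isomorphic quasi-simple groups, or a $p$-group of symplectic type with $p\leq3$. The last two require $n=8$ or $n=9$.

We take the quasi-simple groups of each degree, and their modular degrees, from \cite{HM}. Character values and maximal subgroups are in \cite{At}. The outer automorphism groups which occur have no prime factor larger than three.

\emph{The cases $n=5,9,10$.} For $n=5$ no possible $G$ has order divisible by $7$, and for $n=9$ none has order divisible by $11$. This contradicts \eqref{prime}. For $n=10$, the order of $G$ is divisible by $25$ by \eqref{degree}. This leaves only $S=\Alt_{11}$, which is excluded by Lemma \ref{alt}.

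\emph{The case $n=7$.} Here $5$ divides $|G|$, so $S$ is $\Alt_8$ or $Sp_6(2)$. The first is excluded by Lemma \ref{alt}. For the second, $V_3$ is irreducible and $v_3(\kappa)=4$, contrary to Lemma \ref{val}.

\emph{The case $n=8$.} Here $|G|=2^6\cdot63\,\kappa$, and a bireflection has trace at least $4$. A central product of copies of $SL_2(5)$ violates (G2). If $S$ is quasi-simple, it is $\Alt_9$, $L_2(8)$, or one of
$$2.\Alt_8,\quad2.\Alt_9,\quad4.L_3(4),\quad2.Sp_6(2),\quad2.O_8^+(2).$$
For these five groups $V_5$ is irreducible and $v_5(\kappa)\in\{1,2\}$, contrary to Lemma \ref{val}. The group $\Alt_9$ is excluded by Lemma \ref{alt}. For $L_2(8)$, the non-central elements of $G$ have traces of absolute value at most $2$.

If $S$ is a $2$-group, then $V_3$ and $V_5$ are irreducible. By Lemma \ref{val}, the image of $G$ in $Sp_6(2)$ has order divisible by $63$, but not by $27$ or $5$. The only such subgroup is $L_2(8)$, whose non-trivial elements fix at most $8$ vectors of $\FF_2^6$. So $|{\rm tr}\,g|^2\leq8$ for non-central $g\in G$, and there are no bireflections.

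\emph{The case $n=6$.} Here $|G|=90\kappa$. If $p=7$ or $p=11$ divides $|S|$, then $v_p(\kappa)=1$, so $V_p$ has a composition factor of dimension at most two. This excludes
$$3.\Alt_7,\quad6.\Alt_7,\quad6.L_3(4),\quad6.U_4(3),\quad2.J_2,\quad SL_2(11).$$
The other groups of order divisible by $5$ are $\Alt_7$, $SL_2(5)$, $6.\Alt_6$, $3.\Alt_6$ and $U_4(2)$. The first is excluded by Lemma \ref{alt}. The second preserves a symplectic form, contrary to (G1). The third has an element of trace $\sqrt2$, contrary to (G2).

If $S=3.\Alt_6$, then $G$ modulo its center lies in the Mathieu group of degree ten. The elements of that group outside $\Alt_6$ have order $4$ or $8$ and centralizers of order at most $8$. So their lifts satisfy $|{\rm tr}\,g|^2\leq8$, and they are not bireflections. Thus $G$ is generated by $S$ and scalars. But the six-dimensional representations of $3.\Alt_6$ are monomial.

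Finally let $S=U_4(2)=W(E_6)^+$. By (G3), $G$ is $S$ or $\{\pm1\}\times S$. In the first case $V_2$ is irreducible and $v_2(\kappa)=5$, which is impossible. In the second, $S\cong PSp_4(3)$ acts on the $2^{12}$ fixed points of $-1$. A generator of the center of a Sylow $3$-subgroup has no eigenvalue $1$, so it fixes exactly one of them. This point is the unique one fixed by the unipotent radical of either maximal parabolic subgroup containing the Sylow subgroup. Hence it is fixed by both parabolic subgroups, and so by $G$. Let $f_i$ be the basic invariant of degree $i$ of $W(E_6)$, and let $J$ be the Jacobian. The invariants of $G$ need the eight generators
$$f_2,\ f_6,\ f_8,\ f_{12},\ f_5^2,\ f_5f_9,\ f_9^2,\ J.$$
So $Y$ is not a hypersurface at the image of this point. This proves Proposition \ref{other}.

\section{The proofs of the main results}\label{secProof}

\subsection{Proof of Theorems \ref{main} and \ref{flat}}
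Suppose that the holonomy of $Y$ is not $SU(n)$, and let $X$ be as in Proposition \ref{reduce}.

If $X$ is an IHS fourfold, the holonomy is $Sp(2)$. The group $G$ acts on $H^2(\oo_X)=\C$ by a character. Its square is the action on $H^4(\oo_X)$, so it is trivial. The character itself is non-trivial because $H^2(\oo_Y)=0$. By Proposition \ref{epw}, $Y$ is an EPW sextic.

In the other two cases, Propositions \ref{other}, \ref{four} and \ref{k3} show that $Y\cong Y_\ell$ and that it is an EPW sextic. The converse in Theorem \ref{main} is the second part of Proposition \ref{epw}.

If the holonomy is trivial, Proposition \ref{k3} determines the six lines up to a projective transformation. Rescaling the $\ell_i$ only rescales the $z_i$, so there is at most one such $Y$. The very special EPW sextic is a quasi-\'etale quotient of an Abelian fourfold \cite[\S\S5--6]{DGKKW}, hence it is this one. \qed

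\subsection{Proof of Corollaries \ref{corIHS} and \ref{cor60}}
An automorphism of an IHS variety multiplies the symplectic form by a constant. If it is non-trivial of finite order and the dimension is at least four, it cannot fix a divisor pointwise. So the quotient map is quasi-\'etale, and the quotient is log terminal with numerically trivial canonical class. A hypersurface with these properties is a Calabi--Yau hypersurface, and Theorem \ref{main} gives Corollary \ref{corIHS}.

For Corollary \ref{cor60}, apply \eqref{port} to $Y$ itself along a general surface section. Summing over the singular points of this section, we get
$$\sum\bigl(\mu+1-1/|\Gamma|\bigr)=90-c_2^{\rm orb}(Y)\cdot H^2.$$
Each term on the left is at least $3/2$. The number $c_2^{\rm orb}(Y)\cdot H^2$ is non-negative, and it vanishes only for quasi-\'etale quotients of Abelian varieties \cite{LT}. So there are at most $60$ points, and Theorem \ref{flat} settles the case of equality. \qed

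\subsection{Final Remarks}

\begin{rem}
The six lines of the flat case are the branch lines of the Vinberg $K3$ surface used in \cite{DGKKW}. Writing them as $p_i-p_j=0$ for $1\leq i<j\leq4$, we obtain $z_{ij}^2=(p_i-p_j)(p'_i-p'_j)$. These are the squared distances between four points of a plane, in isotropic coordinates. Thus the very special EPW sextic is defined by the Cayley--Menger determinant of a tetrahedron, as a polynomial in the edge lengths. The singular planes and the symmetries of that hypersurface are studied in \cite{GGTZ}.
\end{rem}

\begin{rem}
Our results concern only hypersurfaces in projective space, and they do not classify IHS varieties. Proposition \ref{reduce} holds, with the same proof, for complete intersections. Theorem \ref{main} does not, since there are symplectic orbifolds which doubly cover complete intersections of type $(3,4)$ in $\PP^6$ \cite{CGKK}. We do not know which complete intersections have special holonomy.
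\end{rem}

\end{document}
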